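\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{result}{Result}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\eps}{\varepsilon}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\ld}{\mathrm{load}}
\newcommand{\dis}{\mathrm{dis}}
\newcommand{\sun}{\mathrm{sun}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Vin}{V_{\mathrm{in}}}
\newcommand{\Vout}{V_{\mathrm{out}}}
\newcommand{\E}{\mathbf{E}}

\title{Sublinear Algorithms for TSP via the Held--Karp Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider estimating the cost of the \emph{traveling salesman problem} (TSP) from distance queries. Our main result is that for every fixed $\eps>0$, the Held--Karp bound of an arbitrary $n$-point metric can be estimated within a factor $1+\eps$ in $n^{2-\Omega_\eps(1)}$ time. Every bound on the integrality gap of this relaxation therefore becomes a sublinear time estimator.

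In $n^{2-\Omega(1)}$ time we obtain the factor $3/2$ for metric TSP, improving the factor $2-\Omega(1)$ of Azarmehr and Behnezhad, and $7/5+\eps$ for graphic TSP, improving the factor $5/3+\eps$ of Behnezhad, Roghani, Rubinstein, and Saberi. We also prove that the integrality gap for $(1,2)$-TSP is at most $6/5$. This gives the factor $6/5+\eps$ for $(1,2)$-TSP and, up to an additive $\eps n$, the factor $4/5$ for maximum path cover. The previous factors were about $1.413$ and $0.587$.

The form of our running time is optimal: no exponent below $2$ works for all $\eps$, even in $(1,2)$-metrics.
\end{abstract}

\section{Introduction}

In metric TSP we are given $n$ points whose distances obey the triangle inequality, and we want the length of a shortest tour through them. The distance matrix has $\Theta(n^2)$ entries. We ask how well the length can be estimated by an algorithm that has time to read only a vanishing fraction of the matrix.

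Czumaj and Sohler \cite{CS} obtained the factor $2+\eps$ in $\Ot(n)$ time by estimating the weight of a minimum spanning tree. For two decades, better factors were known only under extra assumptions \cite{CKK,BRRS,CKT}. The main examples are \emph{$(1,2)$-TSP}, where all distances are $1$ or $2$, and \emph{graphic TSP}, where they are the distances of an unweighted graph. Very recently, Azarmehr and Behnezhad \cite{AB} went below $2$ for general metrics, by an absolute constant, in $n^{2-\Omega(1)}$ time. These guarantees are much weaker than those available when the whole input can be read.

\paragraph{The Held--Karp Bound:} The best known guarantees for metric and graphic TSP are proved against the subtour linear program, whose value is the Held--Karp bound. We estimate this value to any constant accuracy.

\begin{result}[Formally as Theorem~\ref{thm:main}]\label{res:hk}
For every fixed $\eps>0$, the Held--Karp bound of any metric can be $(1+\eps)$-approximated w.h.p.\ in $n^{2-\Omega_\eps(1)}$ time.
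\end{result}

The exponent has to approach $2$ as $\eps\to0$ (Theorem~\ref{thm:lower}). Also, the same statement is false for the tour length, for which some constant factor above $1$ needs $\Omega(n^2)$ queries \cite{CKK}.

\paragraph{Maximum Path Cover and $(1,2)$-TSP:} A path cover is a set of vertex disjoint paths, and its size is its number of edges. Behnezhad, Roghani, Rubinstein, and Saberi \cite{BRRS} estimate the maximum size within a factor $1/2-\eps$, and $(1,2)$-TSP within $3/2+\eps$, in $\Ot(n)$ time. Alipour and Nowzari \cite{AN} reach about $0.587$ and $1.413$ in $n^{2-\Omega(1)}$ time. (All path cover estimates have an additive error $\eps n$, which is unavoidable.) To our knowledge, the best previous bound on the integrality gap for $(1,2)$-TSP is $5/4$, due to Mnich and M\"omke \cite{MM}. We lower it to $6/5$, in a form that also applies to path covers.

\begin{result}[Formally as Theorem~\ref{thm:path}]
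For every fixed $\eps>0$, maximum path cover can be $(4/5,\eps)$-approximated, and $(1,2)$-TSP can be $(6/5+\eps)$-approximated, w.h.p.\ in $n^{2-\Omega_\eps(1)}$ time.
\end{result}

\paragraph{Graphic and Metric TSP:} For graphic TSP, the best previous subquadratic factor is $5/3+\eps$ \cite{BRRS}. Combining Result~\ref{res:hk} with known integrality gaps gives the following.

\begin{result}[Formally as Theorem~\ref{thm:metric}]
Metric TSP can be $3/2$-approximated w.h.p.\ in $n^{2-\Omega(1)}$ time. Graphic TSP can be $(7/5+\eps)$-approximated w.h.p.\ in $n^{2-\Omega_\eps(1)}$ time.
\end{result}

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Problem & $\Ot(n)$ time & $n^{2-\Omega(1)}$ time, before & $n^{2-\Omega(1)}$ time, \textbf{this work}\\
\hline\hline
Path cover & $1/2$ \cite{BRRS} & $0.5868\ldots$ \cite{AN} & $4/5$\\
$(1,2)$-TSP & $3/2$ \cite{BRRS} & $1.4131\ldots$ \cite{AN} & $6/5$\\
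Graphic TSP & $11/6$ \cite{BRRS} & $5/3$ \cite{BRRS} & $7/5$ ($89/64$ using \cite{GST})\\
Metric TSP & $2$ \cite{CS} & $2-\Omega(1)$ \cite{AB} & $3/2$\\
\hline
\end{tabular}
\caption{Approximation factors, with $\eps$ terms omitted.}
\end{table}

We do not improve the factors attainable in $\Ot(n)$ time. For path cover and $(1,2)$-TSP, doing so would require progress on sublinear matching \cite{BRRS}. For these two problems we also stay short of the polynomial time factors $6/7$ and $8/7$ of Berman and Karpinski \cite{BK}. The saving in our exponent is very small, and we have not optimized it.

\paragraph{Further related work:} The closest work is \cite{AB}. It studies the same linear program, treats a small core of the metric explicitly, and controls violated dual constraints by a vertex cover. Its goal is to distinguish the two extreme values of the ratio between the Held--Karp bound and the spanning tree weight. Approximation schemes in $n^{2-\Omega_\eps(1)}$ time were known for matching size \cite{BKS} and earth mover's distance \cite{BR}. Alipour \cite{Ali} studies the Held--Karp bound in the semi-streaming model.

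\section{Technical Overview}

There are two difficulties. A general metric has many scales, which interact over long distances. Also, the useful edges may be hidden among many others of the same length.

\paragraph{Separating the scales.} Sample a polynomially small fraction $Z$ of the points. Points far from $Z$ have few points near them, so that part of the instance has an explicit sparse description. For the other points, we may treat $Z$ as a single root.

We then show that the balls containing many well-separated points have small total radius, even when summed over \emph{all} scales (Lemma~\ref{lem:packing}). So their centers can be attached to the root almost for free. Afterwards, the metric around each point looks low-dimensional at the scale of its distance to the root. We group points by this distance and cut each group into small clusters that communicate through constantly many portals. All finer scales are handled by solving linear programs inside a cluster. Portals come from \cite{Arora,Talwar}, and the partition is that of \cite{CKR}. A related separation of dense regions appears in \cite{BGK}.

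\paragraph{Finding the useful edges.} We keep a bounded degree graph $H$ on the portals and solve, locally, a regularized dual that enforces only the constraints of $H$. We then add to $H$ a large matching of violated constraints. Strong concavity shows that a constant number of rounds suffices.

Boosting through oracles for implicitly defined matchings is the strategy of Bhattacharya, Kiss, and Saranurak \cite{BKS}. We need their kind of oracle when the portals are only a polynomially small fraction of all points, so we give a new construction. It uses the sampled simulation of a fractional matching by doubling, as in \cite{GGKMR,KMNT}.

\paragraph{Implications for TSP:} For metric and graphic TSP we apply known integrality gaps. For path covers, a theorem of Kaneko reduces the gap question to graphs that can be partitioned into paths on at least three vertices. We then charge the fractional solution to the edges of an optimal such partition.

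\section{Preliminaries}

\paragraph{Problem Definition:} The input is a metric $d$ on a set $V$ of $n$ points. A distance query or an arithmetic operation takes unit time. We write $\tau$ for the optimal tour length, $\MST$ for the minimum spanning tree weight, and $B(v,t)$ for a closed ball. An $\alpha$-approximation of a cost $c$ is a number in $[c,\alpha c]$.

Graphs are accessed by adjacency matrix queries. We write $\rho(G)$ for the maximum size of a path cover and $\mu(G)$ for that of a matching. An $(\alpha,\eps)$-approximation of $\rho(G)$ is a number in $[\alpha\rho(G)-\eps n,\rho(G)]$.

\paragraph{The Relaxation:} Let $\partial S$ be the set of pairs with exactly one end in $S$. Define
\[
\HK(V)=\min\Big\{\sum_e d(e)x_e:\ x\ge0,\ \ x(\partial S)\ge2\text{ for all }\emptyset\ne S\subsetneq V\Big\}.
\]
We abbreviate $\HK=\HK(V)$. It is standard that $\MST\le\HK\le\tau\le2\MST$.

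\begin{proposition}[\cite{GB}]\label{prop:degree}
For $n\ge3$, some optimal $x$ has $x(\partial v)=2$ for all $v$. Such an $x$ has total weight $n$, and has weight at most $|S|-1$ inside every $\emptyset\ne S\subsetneq V$.
\end{proposition}

\paragraph{Algorithmic Tools:} Besides the Chernoff and Hoeffding bounds, we use three results.

\begin{proposition}[\cite{CS}]\label{prop:mst}
The weight $\MST$ can be $2$-approximated w.h.p.\ in $\Ot(n)$ time.
\end{proposition}

\begin{proposition}[\cite{CQ}]\label{prop:cq}
Given a connected weighted graph with $m$ edges, the Held--Karp bound of its shortest path metric can be $(1+\eps)$-approximated w.h.p.\ in $\Ot(m/\eps^2)$ time.
\end{proposition}

\begin{proposition}[\cite{Gha}]\label{prop:mis}
Given the neighbor lists of a graph with $n^{O(1)}$ vertices and maximum degree at most $\Delta$, a randomized local algorithm w.h.p.\ answers all membership queries to one maximal independent set, each with $(\Delta\log n)^{O(1)}$ time and list accesses.
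\end{proposition}

\paragraph{Conventions:} Fix $\eps\in(0,1/2]$ and let $n$ be large. Set
\[
\Lambda=2^{\lceil2/\eps\rceil},\qquad C=8\Lambda,\qquad M=K^2,\qquad \Phi=n^{\delta},
\]
where $K\ge32$ is a power of two with $C\log_2(8K)/K\le\eps$. The constant $\delta>0$ is chosen last. The notation $O(\cdot)$ hides absolute constants, while $O_\eps(\cdot)$ and $\Ot(\cdot)$ may depend on $\eps$.

An oracle is \emph{fast} if each answer takes $n\Phi^{O_\eps(1)}$ time, where the exponent does not depend on $\delta$. A procedure making $\Phi^{O_\eps(1)}$ calls to fast oracles is again fast. We compose such procedures only $O_\eps(1)$ times, and finally choose $\delta$ so small that all resulting powers of $\Phi$ are at most $\sqrt n$. Random choices are drawn on first use and stored, so all answers are consistent.

In Sections~\ref{sec:decomp}--\ref{sec:estimator} the metric is normalized as follows. Using Proposition~\ref{prop:mst}, rescale so that $n/\eps\le\MST\le2n/\eps$. Then replace each distance $d$ between distinct points by $\lfloor d\rfloor+1$. The result is a metric, and by Proposition~\ref{prop:degree} its Held--Karp bound is larger by at most $n\le\eps\HK$. So distances are positive integers and $n\le\HK=O(n/\eps)$.

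\section{A Decomposition of the Held--Karp Bound}\label{sec:decomp}

Put each point in $Z$ independently with probability $\Phi^{-5}$, and compute $r_0(v)=d(v,Z)$ for all $v$. W.h.p.\ $3\le|Z|\le2n/\Phi^5$, so this takes $O(n^2/\Phi^5)$ time. A fixed set of at least $\Phi^6$ points misses $Z$ with probability at most $e^{-\Phi}$. Hence w.h.p.\ the \emph{private ball} $\{u:d(u,v)<r_0(v)\}$ of every $v$ has fewer than $\Phi^6$ points. It can be listed with $n$ queries.

\subsection{Attaching Heavy Balls to the Root}

A \emph{scale} is a number $2^j$ with $j\in\mathbb Z$. A pair $(a,t)$, consisting of a center $a\in V$ and a scale $t$, is \emph{heavy} if $B(a,t)$ contains $M$ points with pairwise distances greater than $t/K$. Heavy pairs have $t\ge1$, and they use $O_\eps(\log n)$ scales.

\begin{lemma}\label{lem:packing}
For each scale $t$, let $A_t$ be a set of points with pairwise distances greater than $4t$, such that $(a,t)$ is heavy for all $a\in A_t$. Then $\sum_t t|A_t|\le8\log_2(8K)\,\MST/K$.
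\end{lemma}
\begin{proof}
Embed $V$ isometrically in $\ell_\infty^n$. Draw the edges of a minimum spanning tree as segments, and let $\Gamma$ be their union. Let $\mathcal H(s)$ be the infimum of the sum of diameters over finite covers of $\Gamma$ by sets of diameter less than $s$. This function is nonincreasing and takes values in $[0,\MST]$.

Fix $t$, put $s=t/(2K)$, and take such a cover. Let $a\in A_t$, and let $p$ be one of the $M$ points witnessing that $(a,t)$ is heavy. Since $\Gamma$ is connected, the distance from $p$ takes every value in $[0,s/2]$ on $\Gamma$. So the sets that come within $s/2$ of $p$ have total diameter at least $s/2$. No set does this for two witnesses of $a$, as they are more than $2s$ apart.

All these sets lie within distance $t+3s/2<2t$ of $a$. Thus different points of $A_t$ use different sets, and the union of the sets used by $a$ has diameter less than $4t$. Replacing them by their union saves at least $Ms/2-4t\ge Kt/8$. Therefore
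\[
\mathcal H(t/(2K))-\mathcal H(4t)\ge Kt|A_t|/8.
\]
Summed over $t$, the left side telescopes to at most $\log_2(8K)\,\MST$.
\end{proof}

Define a directed graph on the heavy pairs, with an arc from $(a,t)$ to $(b,s)$ if $d(a,b)+s\le Ct$. A heavy pair $(a,t)$ is \emph{terminal} if $r_0(a)\le Ct$. It is \emph{rooted} if it has a directed path, possibly of length zero, to a terminal pair. The \emph{price} of a point is
\[
r(v)=\min\Big\{r_0(v),\ \min_{(a,t)\text{ rooted}}\big(d(v,a)+4t\big)\Big\}.
\]
The function $r$ is $1$-Lipschitz, vanishes on $Z$, and is at least $1$ elsewhere.

\begin{lemma}\label{lem:price}
The following hold w.h.p.
\begin{enumerate}
\item[(i)] There is a fast oracle for $r$.
\item[(ii)] If $t$ is a scale with $r(v)/C\le t<r(v)/4$, then $(v,t)$ is not heavy.
\item[(iii)] There is a set $R\supseteq Z$ with $d(v,R)\le r(v)$ for all $v$, and a set $E_R$ of edges of total length at most $40\eps\MST$ that connects each point of $R$ to $Z$.
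\end{enumerate}
\end{lemma}
\begin{proof}
(i) Only pairs with $d(v,a)+4t<r_0(v)$ affect $r(v)$. Their balls lie in the private ball of $v$, so we can list them and test heaviness by brute force in $n+\Phi^{O(M)}$ time.

We test whether a heavy pair is rooted by breadth first search, stopping at the first terminal pair. If $(a,t)$ is not terminal, the ball $B(b,s)$ of each out-neighbor lies in the private ball of $a$, so the out-neighbors can be listed in the same way. The directed graph does not depend on $Z$. So w.h.p.\ every pair that reaches at least $\Phi^6$ distinct centers reaches a center in $Z$, and is rooted. We may therefore also stop after seeing $\Phi^6$ centers.

(ii) Suppose $(v,t)$ is heavy and $r(v)\le Ct$. If $r(v)=r_0(v)$, then $(v,t)$ is terminal. Otherwise it has an arc to the rooted pair that attains $r(v)$. In both cases it is rooted, so $r(v)\le4t$.

(iii) Among the centers of rooted pairs of scale $t$, choose a maximal set $A_t$ with pairwise distances greater than $4t$. Let $R=Z\cup\bigcup_tA_t$. Represent each rooted pair $(a,t)$ by $(a',t)$, where $a'$ is a nearest point of $A_t$. Then $d(a,a')\le4t$, which gives $d(v,R)\le r(v)$.

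The \emph{depth} of a rooted pair is the number of arcs on a shortest path to a terminal pair. For each representative $(a',t)$, take a pair $(a,t)$ of least depth that it represents. If $(a,t)$ is terminal, join $a'$ to a nearest point of $Z$. Otherwise let $(b,s)$ be the next pair on a shortest path, and join $a'$ to the center of the representative of $(b,s)$. In both cases the edge has length at most $(4C+4)t$. The least represented depth decreases along these edges, so they lead to $Z$. By Lemma~\ref{lem:packing}, their total length is at most $5C\sum_tt|A_t|\le40\eps\MST$.
\end{proof}

\subsection{Splitting into Bands}

For $U\subseteq V\setminus Z$, add a \emph{root} $o$ with $d(v,o)=r(v)$. Let $h(U)$ be the minimum cost of a vector $x\ge0$ on the pairs of $U\cup\{o\}$ such that $x(\partial S)\ge2$ for all nonempty $S\subseteq U$.

Choose $\alpha,\alpha'$ independently and uniformly in $[0,1]$. Put $\theta=\Phi^{2+\alpha}$ and $\theta_i=\Lambda^{i+\alpha'}$ for $i\in\mathbb Z$. Define
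\[
\Vout=\{v:r_0(v)>\theta\},\quad \Vin=\{v:0<r_0(v)\le\theta\},\quad U_i=\{v\in\Vin:\theta_i<r(v)\le\theta_{i+1}\}.
\]
We call the sets $U_i$ \emph{bands}. Prices in $\Vin$ lie in $[1,\Phi^3]$, so we need to consider only $O(\log n)$ bands. Each has a fast membership oracle.

\begin{lemma}\label{lem:split}
Let $\Sigma=\HK(\Vout\cup Z)+\sum_ih(U_i)$. Then $\Sigma\ge(1-80\eps)\HK$ always, and $\E_{\alpha,\alpha'}[\Sigma]\le(1+O(\eps))\HK$.
\end{lemma}
\begin{proof}
For the first bound, add up optimal solutions for all the terms. Replace each root edge $vo$ by an edge from $v$ to a nearest point of $R$, and add two copies of $E_R$. We check that the result is feasible for $V$.

A cut that splits $\Vout\cup Z$ is covered by the first solution. Any other cut has a side $S\subseteq\Vin$. If $S$ meets $R$, the copies of $E_R$ cover it. Otherwise choose $i$ with $S\cap U_i\ne\emptyset$. All edges of the $i$-th solution that leave $S\cap U_i$ now leave $S$.

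For the second bound, let $x$ be optimal for $V$. The image of $x$ under a surjective map of the points is feasible, because the preimage of a cut is a cut. We obtain a solution for $\Vout\cup Z$ by moving each point of $\Vin$ to its nearest point of $Z$. We obtain one for $U_i$ by mapping all points outside $U_i$ to $o$.

We make two changes that preserve feasibility. First, take a spanning forest of the graph on $Z$ that joins pairs at distance at most $3\Phi^4$. Add two copies of it to the first solution, at cost $O(n/\Phi)$, and delete from the image of $x$ all edges between points of $Z$ at distance at most $3\Phi^4$. Second, in each band replace every edge $uv$ with $u,v\ne o$ and $d(u,v)\ge\Phi^4$ by $uo$ and $vo$.

Consider one unit of $x$ on a pair $uv$ of length $d$. Its total cost in all the solutions is as follows.
\begin{itemize}
\item If $u,v\in\Vout$, the cost is $d$.
\item If $u\notin\Vout$ and $v\in\Vout$, the cost is at most $d+2\theta$. This case requires $r_0(u)\le\theta<r_0(v)$, and $\theta$ has density at most $1/(\theta\ln\Phi)$. So the expected excess is at most $2d/\ln\Phi$.
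\item If $u,v\notin\Vout$ and $d\ge\Phi^4$, the cost is at most $d+4\theta\le(1+4/\Phi)d$.
\item If $u,v\notin\Vout$ and $d<\Phi^4$, the edge contributes nothing to the first solution. Say $r(u)\le r(v)$. The cost is $d$ if $u$ and $v$ share a band, and otherwise it is $r(u)+r(v)\le d+2r(u)$. For $r(u)>0$, some $\theta_i$ separates the two prices with probability at most $\ln(r(v)/r(u))/\ln\Lambda\le\eps d/r(u)$. So the expected excess is at most $2\eps d$.
\end{itemize}
Summing over the pairs proves the bound.
\end{proof}

\begin{lemma}\label{lem:outer}
The value $\HK(\Vout\cup Z)$ can be $(1+O(\eps))$-approximated w.h.p.\ in $\Ot(n^2/\Phi)$ time.
\end{lemma}
\begin{proof}
Greedily choose a maximal set $Y\subseteq\Vout$ with pairwise distances greater than $\Phi$. Since $|Y|\le1+\tau/\Phi$, this takes $O_\eps(n^2/\Phi)$ time. Build a graph on $\Vout\cup Z$ from all pairs with an end in $Y\cup Z$, and all pairs inside $B(y,\Phi^2)$ for each $y\in Y$. These balls lie in private balls, so the graph has $O_\eps(n^2/\Phi)$ edges.

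Let $u,v\in\Vout$, and let $y\in Y$ be within $\Phi$ of $u$. If $d(u,v)\le\Phi^2-\Phi$, then $uv$ is an edge. Otherwise the path $u,y,v$ has length at most $d(u,v)+2\Phi=(1+o(1))d(u,v)$. Now apply Proposition~\ref{prop:cq}.
\end{proof}

\subsection{Clusters and Portals}

Fix a band $U=U_i$, and let $t=t_i$ be the scale in $[\theta_i/8,\theta_i/4)$. Every $v\in U$ has $4t<r(v)\le Ct$. So $B(v,t)$ lies in the private ball of $v$, and $(v,t)$ is not heavy by Lemma~\ref{lem:price}.

Let the \emph{centers} of $U$ be a maximal subset with pairwise distances greater than $t/4$, accessed through Proposition~\ref{prop:mis}. Choose a random order of the centers and a uniform radius in $[t/4,t/2]$. Each point of $U$ joins the first center within that radius. The nonempty classes are the \emph{clusters}.

In each cluster $X$, greedily choose a maximal set $P_X$ of \emph{portals} with pairwise distances greater than $t/K$. Then $|X|<\Phi^6$ and $|P_X|<M$. A fast oracle returns the cluster of a point together with its portals. Write $P=P_i=\bigcup_XP_X$.

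Let $h'(U)$ be the value of the program for $h(U)$ when only two kinds of edges are allowed. An \emph{inner} edge joins two points of one cluster. An \emph{outer} edge joins two members of $P\cup\{o\}$. A pair of both kinds gets two variables.

\begin{lemma}\label{lem:portal}
We have $h(U)\le h'(U)$ and $\E[h'(U)]\le(1+O(\eps))h(U)$. Moreover, $\sum_it_i|P_i|\le8M\tau$.
\end{lemma}
\begin{proof}
The first inequality is immediate. We next show that $u,v\in U$ lie in different clusters with probability at most $4(1+\ln M)d(u,v)/t$. We may assume $d(u,v)\le t/2$. List the centers within $t/2$ of $\{u,v\}$ in order of distance from $\{u,v\}$. They lie in $B(u,t)$, so there are fewer than $M$.

If $u$ and $v$ are separated, the first center to capture either of them captures exactly one. For this to be the $j$-th center of the list, the radius must fall in an interval of length at most $d(u,v)$, and that center must precede the $j-1$ closer ones. This has probability at most $4d(u,v)/(tj)$. Summing over $j$ gives the bound.

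Now take an optimal solution for $h(U)$. Reroute each edge between clusters through the portals nearest to its ends in their clusters. This adds at most $4t/K$, and so at most $16(1+\ln M)d(u,v)/K=O(\eps)d(u,v)$ in expectation. Reroute each root edge $vo$ likewise, adding at most $2t/K\le\eps r(v)$. Replacing an edge by a path preserves feasibility.

Finally, take the centers of all bands whose index has a fixed parity, together with one point of $Z$. A center of $U_i$ is at distance at least $t_i/4$ from all the other points taken. Within its band this holds by construction. For the other points it holds because $r$ is $1$-Lipschitz. A tour of these points has length at most $\tau$, so the scales of these centers sum to at most $4\tau$. There are two parities, and each center accounts for fewer than $M$ portals.
\end{proof}

\section{A Local Query Process for Matchings with Hidden Labels}

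The edges we will look for are determined by labels on their ends. A label costs at least $n$ time to compute, so we cannot compute all of them.

\begin{lemma}\label{lem:matching}
Let $\lambda:V\to\mathcal L$ be a labeling with $|\mathcal L|=O_\eps(1)$. Suppose that a symmetric rule decides in $O_\eps(1)$ time, for $u\ne v$ and $a,b\in\mathcal L$, whether $(u,a)$ and $(v,b)$ are adjacent. Let $G$ join $u$ and $v$ when $(u,\lambda(u))$ and $(v,\lambda(v))$ are adjacent. Let $B$ be a graph on $V$ of maximum degree $O_\eps(1)$.

If $\lambda$ and the neighbor lists of $B$ have fast oracles, then in $\Ot(n^2/\Phi)$ time we can w.h.p.\ construct a fast oracle for partners in a matching $F\subseteq G\setminus B$, such that $G\setminus B$ has a vertex cover of size $O(|F|+n/\Phi^4)$.
\end{lemma}
\begin{proof}
Let a label query take at most $n\sigma$ time, where $1\le\sigma\le\Phi^{O_\eps(1)}$. Put $q=\Phi\sigma$ and $\Delta=q\log^4n$. Let $J$ be least with $2^J\Delta\ge n$, and put $\Delta_j=2^{J-j}\Delta$. A \emph{state} is an element of $V\times\mathcal L$. We identify a point $v$ with its true state $(v,\lambda(v))$.

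\emph{Levels.} We compute explicit sets of states $A_0\supseteq\dots\supseteq A_J$, where $A_0$ contains all states. Let $\deg_j(s)$ be the number of points in $A_j$ adjacent to the state $s$, and let
\[
w_j(s)=\sum_{i\le j}\deg_i(s)/\Delta_i.
\]
In round $j=0,\dots,J$, sample each point afresh with probability $1/q$ and compute the labels of the sample. Estimate $\deg_j(s)$, for every $s\in A_j$, as $q$ times its value in the sample. For $j<J$, let $A_{j+1}$ consist of the states of $A_j$ whose resulting estimate of $w_j$ is at most $1$. The total time is $\Ot((n/q)\cdot n\sigma)=\Ot(n^2/\Phi)$.

We show by induction that w.h.p.\ each estimate in round $j$ has error at most $\Delta_j/(2J+2)$. For $j\ge1$ and $s\in A_j$, the earlier rounds give $w_{j-1}(s)\le3/2$. Hence $\deg_j(s)\le\deg_{j-1}(s)\le3\Delta_j$. This bound also holds for $j=0$. By the Chernoff bound, an estimate fails with probability $\exp(-\Omega(\log^2n))$.

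The \emph{level} of $s$ is the largest $j$ with $s\in A_j$. A state of level $j$ thus has $w_j(s)\le9/2$, and it has $w_j(s)>1/2$ if $j<J$.

\emph{Sparsification.} Give each pair of points an independent uniform number in $[0,1]$. Two adjacent states are \emph{linked} if the number of their pair of points is at most $\sum_{i\le m}2^{i-J}$, where $m$ is the smaller of their levels. This threshold is at least $1$ if $m=J$, and less than $1$ otherwise. So a state $s$ of level $j$ is linked to at most $\Delta w_j(s)$ points in expectation, with equality if $j<J$. W.h.p.\ every state is linked to at most $6\Delta$ points, and every state of level below $J$ to at least $\Delta/3$ points. Let $G'\subseteq G$ consist of the linked pairs of points.

\emph{Listing neighbors.} Call $u$ a \emph{candidate} for $v$ if some state $(u,a)$ is linked to the true state of $v$. Once $\lambda(v)$ is known, the candidates for $v$ can be listed in $\Ot(n)$ time with no further label queries. Summed over all $v$, there are at most $6\Delta|\mathcal L|n$ candidates. So at most $n/\Phi^4$ points are \emph{overloaded}, meaning that they have more than $6\Delta|\mathcal L|\Phi^4$ candidates.

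Let $G''$ be $G'\setminus B$ with the overloaded points deleted. It has a fast neighbor oracle: list the candidates, then compute the label of each and test whether it is overloaded. Proposition~\ref{prop:mis}, applied to the line graph of $G''$, gives a fast oracle for a maximal matching $F$ of $G''$.

\emph{The cover.} Let $W_0$ consist of the ends of $F$ and the overloaded points. It covers $G'\setminus B$, so this graph has at most $6\Delta|W_0|$ edges. A point of level below $J$ has degree at least $\Delta/4$ in it, so there are at most $48|W_0|$ such points. Every edge of $G$ between points of level $J$ belongs to $G'$. Hence $W_0$ and the points of level below $J$ together cover $G\setminus B$.
\end{proof}

\section{Our Estimator for the Held--Karp Bound}\label{sec:estimator}

Fix a band $U$ with its clusters, and write $h'=h'(U)$ and $N=|P|$. Until the proof of Theorem~\ref{thm:main}, we divide all lengths by $t$. So prices are at most $C$, and clusters have diameter at most $1$. We use $z$ for weights on outer edges.

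\subsection{A Regularized Dual}

We start with a standard splitting-off argument.

\begin{claim}\label{clm:degree}
Some optimal solution for $h'$ has an outer part $z^*$ with $z^*(\partial p)\le2$ for every portal $p$.
\end{claim}
\begin{proof}
Take an optimal solution of least total outer weight, and suppose $z^*(\partial p)>2$. Call a nonempty subset of $(U\cup\{o\})\setminus\{p\}$ \emph{tight} if its cut has weight exactly $2$. By submodularity, the union of two intersecting tight sets is tight.

Choose $a$ with $z^*_{pa}>0$. If $a$ is in no tight set, we can decrease $z^*_{pa}$. Otherwise let $S$ be the maximal tight set containing $a$. It receives weight at most $2$ from $p$, so some $b\notin S$ has $z^*_{pb}>0$. Decrease $z^*_{pa}$ and $z^*_{pb}$ slightly, and increase $z^*_{ab}$ by the same amount. This lowers only cuts that separate $\{a,b\}$ from $p$, and none of them is tight. The cost does not rise, by the triangle inequality and the Lipschitz property of $r$. Both cases contradict our choice.
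\end{proof}

For a cluster $X$, let $\mathcal Q_X$ be the polyhedron of pairs $(x,\kappa)$, where $x\ge0$ weights the inner edges of $X$ and $\kappa_A\in[0,2]$ for $A\subseteq P_X$, such that
\[
x(\partial T)\ge2\quad(\emptyset\ne T\subseteq X\setminus P_X),\qquad x(\partial T)\ge\kappa_{T\cap P_X}\quad(T\subseteq X).
\]
In particular $\kappa_\emptyset=0$. Then $h'$ is the minimum cost over $z\ge0$ and $(x^X,\kappa^X)\in\mathcal Q_X$ subject to
\begin{equation}\label{eq:coupling}
z(\partial S)+\sum_X\kappa^X_{S\cap X}\ge2\qquad(\emptyset\ne S\subseteq P).
\end{equation}
Indeed, these constraints imply all cut constraints. Conversely, given a feasible solution, let $\kappa^X_A$ be the smaller of $2$ and $\min\{x^X(\partial T):T\subseteq X,\ T\cap P_X=A\}$. The cut constraint for the union of the minimizing sets gives \eqref{eq:coupling}.

For a vector $y\ge0$ indexed by the nonempty sets $S\subseteq P$, define
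\begin{align*}
\pi_y(p)&=\sum_{S\ni p}y_S, & g_X(y)&=\min_{(x,\kappa)\in\mathcal Q_X}\Big(d\cdot x-\sum_Sy_S\kappa_{S\cap X}\Big),\\
\ld_y(e)&=\sum_{S:\,e\in\partial S}y_S, & D(y)&=2\sum_Sy_S+\sum_Xg_X(y).
\end{align*}
Note that $\ld_y(po)=\pi_y(p)$. Each $g_X$ is concave and nonincreasing. Dualizing \eqref{eq:coupling} gives
\begin{equation}\label{eq:strong}
h'=\max\{D(y):\ \ld_y(e)\le d(e)\text{ for all outer edges }e\}.
\end{equation}
Substituting the solution of Claim~\ref{clm:degree} into each $g_X$ and using \eqref{eq:coupling}, we get for every $y\ge0$ that
\begin{equation}\label{eq:weak}
D(y)\le h'+\sum_ez^*_e\big(\ld_y(e)-d(e)\big).
\end{equation}

Set $\eta=\eps/M$, $k=\lceil C/\eta\rceil$, and $\gamma=\eta/C^2$. Let $H$ be a graph on $P$ in which every $P_X$ is a clique. For $y\ge0$ supported on sets of size at most $k$, define
\[
\Psi_H(y)=D(y)-2\sum_{e\in H\cup\{po\,:\,p\in P\}}\big(\ld_y(e)-d(e)\big)_+-\gamma\|\pi_y\|_2^2.
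\]
This function is concave, and the quadratic term ensures that it attains its maximum $\opt(H)$. Adding edges to $H$ cannot increase $\opt(H)$. Let $\dis_H(y)$ be the total weight of the sets $S$ for which $H[S]$ is disconnected.

\begin{claim}\label{clm:basic}
\begin{enumerate}
\item[(i)] $\opt(H)\ge\Psi_H(y)+2\dis_H(y)$ for every $y$ in the domain of $\Psi_H$.
\item[(ii)] Every maximizer $y$ is supported on connected sets and has $\pi_y\le C$.
\item[(iii)] $D(0)\le\opt(H)\le D(0)+2CN$.
\item[(iv)] $\opt(H)\ge h'-3\eta N$.
\end{enumerate}
\end{claim}
\begin{proof}
(i) Replace each set $S$ by the components of $H[S]$, each with weight $y_S$. This preserves $\pi_y$ and the loads of the edges of $H$. It preserves each $g_X$, because $P_X$ is a clique. It increases $\sum_Sy_S$ by at least $\dis_H(y)$.

(ii) Connectivity follows from (i). If $\pi_y(p)>r(p)$, slightly decrease a positive $y_S$ with $p\in S$. The penalty on $po$ compensates for the loss in $2\sum_Sy_S$. The quadratic term strictly improves, and no other term gets worse. So a maximizer has $\pi_y(p)\le r(p)\le C$.

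(iii) We have $\Psi_H(0)=D(0)$. A maximizer has $\sum_Sy_S\le\sum_p\pi_y(p)\le CN$ and $g_X(y)\le g_X(0)$.

(iv) Take an optimal $y$ in \eqref{eq:strong}. It has $\pi_y\le C$, so the sets of size greater than $k$ have total weight at most $CN/k\le\eta N$. Dropping them loses at most $2\eta N$ in $D$. There is no penalty, and the quadratic term is at most $\eta N$.
\end{proof}

\begin{claim}\label{clm:local}
Let $\xi>0$ depend only on $\eps$. Suppose $H$ has maximum degree $O_\eps(1)$ and a fast neighbor oracle. Then there is a fast oracle for a vector $\hat y$, supported on connected sets and with entries in $[0,C]$, such that $\Psi_H(\hat y)\ge\opt(H)-\xi N$.
\end{claim}
\begin{proof}
There are $m=O_\eps(N)$ connected sets of size at most $k$. By Claim~\ref{clm:basic}(ii), we may maximize over the box $[0,C]^m$. The value of $g_X$ and a minimizer $(x,\kappa)$ can be computed in $\Phi^{O_\eps(1)}$ time, since the constraints of $\mathcal Q_X$ are separated by minimum cut computations. We break ties deterministically. The numbers $-\kappa_{S\cap X}$ form a supergradient of $g_X$.

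Thus on the box $\Psi_H$ has a supergradient whose coordinates are at most some $b=O_\eps(1)$ in absolute value. Its coordinate for $S$ depends only on the sets that meet $S$ or a neighbor of $S$.

Run $I$ steps of projected supergradient ascent from $0$, with step size $C/(b\sqrt I)$, and let $\hat y$ be the average iterate. The box has diameter $C\sqrt m$ and the supergradients have norm at most $b\sqrt m$. So the standard error bound is $Cbm/\sqrt I$, which is at most $\xi N$ for some $I=O_\eps(1)$. Projection acts on each coordinate separately. Hence an entry of $\hat y$ depends only on a neighborhood of constant radius in $H$ and on the clusters meeting it.
\end{proof}

\subsection{Adding Violated Constraints}

Choose a constant $\xi\in(0,\eta]$ with
\begin{equation}\label{eq:xi}
2\sqrt{\xi/\gamma}+(k+1)\xi/2\le\eta^2/C,
\end{equation}
and let $T=\lceil2C/\xi\rceil$. Write $H^k$ for the graph joining distinct portals at distance at most $k$ in $H$.

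\begin{center}
\fbox{\parbox{0.93\textwidth}{
\textbf{Algorithm 1:} Estimator for one band.
\begin{enumerate}
\item Let $H_0$ be the union of the cliques on the sets $P_X$.
\item For $j=0,\dots,T-1$:
\begin{enumerate}
\item Let $\hat y_j$ be the vector of Claim~\ref{clm:local} for $H_j$. Label each portal $p$ by $\pi_{\hat y_j}(p)$ rounded down to a multiple of $\eta$. Label all other points $\bot$.
\item Let $G_j$ join portals $u,v$ whose labels sum to more than $d(u,v)+\eta$.
\item Obtain $F_j$ from Lemma~\ref{lem:matching} with $G=G_j$ and $B=H_j^k$. Let $H_{j+1}=H_j^k\cup F_j$.
\end{enumerate}
\item Let $\hat y_T$ be the vector of Claim~\ref{clm:local} for $H_T$. Estimate $\Psi_{H_T}(\hat y_T)$ by sampling.
\end{enumerate}}}
\end{center}

All graphs and vectors here are represented by oracles, and each round uses fresh randomness. Since $T$ and $k$ depend only on $\eps$, induction shows that each $H_j$ has degree $O_\eps(1)$ and a fast oracle, and that each round uses $O_\eps(1)$ labels.

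\begin{lemma}\label{lem:boost}
W.h.p.\ $|\opt(H_T)-h'|=O(\eta N+Cn/\Phi^4)$.
\end{lemma}
\begin{proof}
The lower bound on $\opt(H_T)$ is Claim~\ref{clm:basic}(iv). By Claim~\ref{clm:basic}(iii), some $j<T$ has $\opt(H_j)-\opt(H_{j+1})\le\xi N$. Write $H=H_j$, $H'=H_{j+1}$, $F=F_j$, and $\hat y=\hat y_j$. It suffices to bound $\opt(H')$, since $\opt(H_T)\le\opt(H')$.

Let $y$ maximize $\Psi_{H'}$. Claim~\ref{clm:basic}(i) gives
\[
\opt(H)\ge\opt(H')+2\sum_{e\in H'\setminus H}(\ld_y(e)-d(e))_++2\dis_H(y).
\]
Therefore
\begin{equation}\label{eq:small}
\sum_{e\in F}(\ld_y(e)-d(e))_+\le\xi N/2\qquad\text{and}\qquad\dis_H(y)\le\xi N/2.
\end{equation}
Both $y$ and $\hat y$ have $\Psi_H$-value at least $\opt(H)-\xi N$. Put $f=\pi_y-\pi_{\hat y}$. At their midpoint, $\Psi_H$ is at least $\opt(H)-\xi N+\gamma\|f\|_2^2/4$. Hence
\[
\|f\|_1\le\sqrt N\,\|f\|_2\le2N\sqrt{\xi/\gamma}\le\eta N.
\]

Next we show that $F$ is small. Each $uv\in F$ satisfies
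\[
\eta<\pi_{\hat y}(u)+\pi_{\hat y}(v)-d(u,v)\le|f(u)|+|f(v)|+\big(\ld_y(uv)-d(u,v)\big)+2\sum_{S\ni u,v}y_S.
\]
Since $uv\notin H^k$, a set of size at most $k$ containing $u$ and $v$ is disconnected in $H$. Such a set contains at most $k/2$ edges of $F$. Summing over $F$ and using \eqref{eq:small} and \eqref{eq:xi}, we get
\[
\eta|F|\le\|f\|_1+\xi N/2+k\xi N/2\le\eta^2N/C.
\]
By Lemma~\ref{lem:matching}, $G_j\setminus H^k$ therefore has a vertex cover $W\subseteq P$ of size $O(\eta N/C+n/\Phi^4)$.

Let $uv\notin H'$ be a pair of portals. If it meets $W$, we use $\ld_y(uv)\le2C$, from Claim~\ref{clm:basic}(ii). Otherwise $uv\notin G_j$, and so
\[
\ld_y(uv)-d(u,v)\le\pi_y(u)+\pi_y(v)-d(u,v)\le3\eta+|f(u)|+|f(v)|.
\]
Now apply \eqref{eq:weak}. Since $z^*_e\le2$, the penalties in $\Psi_{H'}$ absorb the terms of the root edges and of the edges of $H'$. Claim~\ref{clm:degree} bounds the remaining terms, and gives
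\[
\opt(H')=\Psi_{H'}(y)\le h'+3\eta N+2\|f\|_1+4C|W|=h'+O(\eta N+Cn/\Phi^4).\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$ there are $\delta>0$ and a randomized algorithm that, given query access to an $n$-point metric, runs in $\Ot(n^{2-\delta})$ time and w.h.p.\ returns $\widetilde\HK$ with
\[
\HK\le\widetilde\HK\le(1+\eps)\HK.
\]
\end{theorem}
\begin{proof}
We first specify the last step of Algorithm 1. Each term of $\Psi_{H_T}(\hat y_T)$ belongs to a set, a cluster, an edge, or a portal. Assign it to the first portal involved. This writes the value as $\sum_{v\in V}\psi(v)$, where $\psi$ has a fast oracle and vanishes outside $P$.

A doubled star with $\kappa=0$ shows that $g_X\le2|X|$. So $|\psi(v)|=O_\eps(\Phi^6)$. By Hoeffding's inequality, $\Phi^{21}$ uniform samples estimate the sum within $n/\Phi^4$ w.h.p. With Claim~\ref{clm:local} and Lemma~\ref{lem:boost}, we obtain $h'(U_i)$ with error $O(\eta t_i|P_i|+Ct_in/\Phi^4)$ in the original units. Since $t_i\le\Phi^3$, Lemma~\ref{lem:portal} bounds the total error over all bands by
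\[
O(\eta M\tau)+O_\eps(n\log n/\Phi)=O(\eps)\HK.
\]

We output the sum of these estimates and the estimate of Lemma~\ref{lem:outer}. By Lemmas~\ref{lem:split} and~\ref{lem:portal}, the random variables $\Sigma-(1-80\eps)\HK$ and $\sum_i(h'(U_i)-h(U_i))$ are nonnegative and have mean $O(\eps)\HK$. By Markov's inequality, the output is $(1\pm O(\eps))\HK$ with probability at least $3/4$.

The running time comes from $O_\eps(\log n)$ applications of Lemma~\ref{lem:matching}, one of Lemma~\ref{lem:outer}, the computation of $r_0$, and $\Phi^{O_\eps(1)}$ fast oracle calls. For small enough $\delta$ the total is $\Ot(n^2/\Phi)$. We abort any run that exceeds this bound and take the median of $O(\log n)$ independent runs. Finally, we undo the normalization, rescale $\eps$, and scale the estimate up to make its error one-sided.
\end{proof}

\section{Our Estimator for Maximum Path Cover and (1,2)-TSP}

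A graph is \emph{factor-critical} if deleting any vertex leaves a perfect matching. A \emph{sun} is $K_1$, $K_2$, or a factor-critical graph on at least three vertices (its \emph{core}) with one pendant edge added at every vertex. Let $\sun(G)$ count the components of $G$ that are suns.

\begin{proposition}[Kaneko \cite{Kan}; see also \cite{KKK}]\label{prop:kaneko}
The vertices of $G$ can be partitioned into paths, each on at least three vertices, if and only if $\sun(G-X)\le2|X|$ for all $X\subseteq V(G)$.
\end{proposition}

Call $x\ge0$ on the edges of $G=(V,E)$ \emph{admissible} if $x_e\le1$ for all edges, $x(\partial v)\le2$ for all vertices, and $x(E(S))\le|S|-1$ whenever $S$ is the vertex set of a cycle. Here $E(S)$ is the set of edges inside $S$.

\begin{lemma}\label{lem:gap}
Every admissible $x$ satisfies $x(E)\le\frac54\rho(G)$.
\end{lemma}

We first prove a special case, using exchange arguments of the kind found in \cite{BK,MM}.

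\begin{claim}\label{clm:factor}
Lemma~\ref{lem:gap} holds if $V$ can be partitioned into paths, each on at least three vertices.
\end{claim}
\begin{proof}
Take such a partition with the fewest parts. A part is \emph{cyclic} if its vertices span a cycle. A vertex is \emph{free} if it lies in a cyclic part or is an end of a noncyclic part. By minimality, adjacent free vertices lie in the same cyclic part.

Set $w_s=1/2$ for vertices of cyclic parts of size at least four, $w_s=1$ for all other free vertices, and $w_s=0$ for the remaining vertices. For a non-free vertex $v$, let $\ell(v)=\sum_sw_sx_{vs}\le2$. For a cyclic part $Q$, let $w_Q$ be the common weight of its vertices. Then
\begin{align}
x(E)&=\sum_v\Big(\frac12-\frac{w_v}4\Big)x(\partial v)+\frac14\sum_{uv\in E}(w_u+w_v)x_{uv}\notag\\
&\le\sum_v\Big(1-\frac{w_v}2\Big)+\frac14\sum_{v\text{ not free}}\ell(v)+\sum_{Q\text{ cyclic}}\frac{w_Q}2\,x(E(Q)).\label{eq:charge}
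\end{align}

\emph{Claimed edges.} Consider a noncyclic part $p_1\dots p_j$, written from left to right. An \emph{outside neighbor} of one of its vertices is an adjacent free vertex of another part. An interior vertex $v$ \emph{claims} its left path edge if it is adjacent to $p_1$ or has an outside neighbor. It claims its right path edge if it is adjacent to $p_j$ or has an outside neighbor. Then $\ell(v)$ is at most the number of edges that $v$ claims.

Suppose both ends claim the edge $p_ip_{i+1}$. If $p_i$ were adjacent to $p_j$, the path $p_1\dots p_ip_j\dots p_{i+1}$ could be closed into a cycle or joined to another part. So $p_i$ is not adjacent to $p_j$, and symmetrically $p_{i+1}$ is not adjacent to $p_1$. Hence both have outside neighbors.

Let $s$ and $s'$ be any outside neighbors of $p_i$ and $p_{i+1}$, respectively. They lie in the same part, since otherwise deleting $p_ip_{i+1}$ and attaching the two halves turns three parts into two. They are not the two ends of a spanning path of that part, since otherwise we can insert it between $p_i$ and $p_{i+1}$.

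\emph{Runs.} A \emph{run} is a maximal sequence of interior vertices joined by doubly claimed edges. Different runs claim disjoint sets of edges. A run of $m\ge2$ vertices claims $m+1$ edges. Only its first vertex can be adjacent to $p_1$, and only its last to $p_j$. By the previous paragraph, there are two cases.
\begin{itemize}
\item All outside neighbors of the run lie in one cyclic part of size at least four. Then each vertex $v$ of the run has $\ell(v)\le1+(x_{vp_1}+x_{vp_j})/2$, so the sum of $\ell$ over the run is at most $m+1$.
\item The run has a single outside neighbor $s$, adjacent to all its vertices, and $w_s=1$. If $s$ sends weight $a$ to the run, the sum of $\ell$ is at most $2+a\le(m+1)+(a-1)$.
\end{itemize}
In the second case, if $a>1$, put $\sigma_s=a-1$. This happens for at most one run per vertex $s$. Put $\sigma_s=0$ for all other vertices. If $\sigma_s>0$, then $s$ sends weight at most $1-\sigma_s$ into its own part.

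\emph{Paying for the excess.} Suppose $\sigma_s>0$ and $s$ is an end of a noncyclic part $Q$, with path neighbor $u$. Then $u$ has no outside neighbor. Otherwise we could insert $s$ between two vertices of its run, which keeps the ends of that path, and then join $Q-s$ through $u$ to another part.

So $u$ is a run by itself. It claims the edge $su$, while $x_{su}\le1-\sigma_s$. Thus $\ell(u)$ falls short of the number of edges that $u$ claims by at least $\sigma_s$. If $|Q|=3$, the shortfalls due to the two ends add up. Summing over all runs gives
\[
\sum_{v\text{ not free}}\ell(v)\le\sum_{Q\text{ noncyclic}}(|Q|-1)+\sum_{Q\text{ cyclic},\,|Q|=3}\ \sum_{s\in Q}\sigma_s.
\]
For a cyclic part $Q$ of size three we have $2x(E(Q))+\sum_{s\in Q}\sigma_s\le4$. This is clear if no $\sigma_s$ is positive. If exactly one is, then $x(E(Q))\le2-\sigma_s$. If at least two are, then summing the degrees inside $Q$ bounds the left side by $1+1+2$.

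Now substitute into \eqref{eq:charge}. A noncyclic part of size $j$ contributes at most $(j-1)+(j-1)/4$. A cyclic part of size three contributes at most $3/2+1$. A cyclic part of size $j\ge4$ contributes at most $3j/4+(j-1)/4$. Each is at most $\frac54(j-1)$, and the sum of $j-1$ over the parts is at most $\rho(G)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Choose $X$ maximizing $\sun(G-X)-2|X|$. If a component $Q$ of $G-X$ is not a sun, maximality gives $\sun(Q-X')\le2|X'|$ for all $X'\subseteq Q$. By Proposition~\ref{prop:kaneko} and Claim~\ref{clm:factor}, $Q$ has a path cover of size at least $\frac45x(E(Q))$.

A sun $Q$ has such a path cover too, and we can require any one prescribed vertex to have degree at most one in it. This is clear for $K_1$ and $K_2$. If the core has $m\ge3$ vertices, then $x(E(Q))\le3m/2$. Let $v$ be the prescribed vertex, or its neighbor if it is pendant. The pendant edges and a perfect matching of the core minus $v$ give $(3m-1)/2\ge\frac89x(E(Q))$ edges.

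Each $X'\subseteq X$ is adjacent to at least $2|X'|$ suns of $G-X$, since otherwise $X\setminus X'$ would be a better choice. By Hall's theorem, we can assign two adjacent suns to each vertex of $X$, using no sun twice. Prescribe the points of attachment and add these $2|X|$ edges. The result is a path cover of $G$. The edges meeting $X$ have $x$-weight at most $2|X|$, which completes the proof.
\end{proof}

\begin{theorem}\label{thm:path}
Every $(1,2)$-metric satisfies $\tau\le\frac65\HK$. For every fixed $\eps>0$, there are algorithms running in $n^{2-\Omega_\eps(1)}$ time that w.h.p.\ return a $(6/5+\eps)$-approximation of $(1,2)$-TSP and a $(4/5,\eps)$-approximation of maximum path cover.
\end{theorem}
\begin{proof}
Identify a $(1,2)$-metric with the graph $G$ of its pairs at distance $1$. Joining up the paths of a cover gives $\HK\le\tau\le2n-\rho(G)$.

Restrict the solution of Proposition~\ref{prop:degree} to $G$. Its weight there is $2n-\HK$. If $G$ is not Hamiltonian, the restriction is admissible, so
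\begin{equation}\label{eq:rho}
\tfrac45(2n-\HK)\le\rho(G)\le2n-\HK.
\end{equation}
Hence $\tau\le\frac25n+\frac45\HK\le\frac65\HK$. If $G$ is Hamiltonian, then $\tau=\HK=n$, and \eqref{eq:rho} still holds for $n\ge5$.

Apply Theorem~\ref{thm:main} with accuracy $\eps/2$. Return $\frac65\widetilde\HK$ for TSP and $\frac45(2n-\widetilde\HK)$ for path cover. The guarantees follow from the bounds above and $\HK\le2n$.
\end{proof}

\section{Our Estimator for Metric and Graphic TSP}

Karlin, Klein, and Oveis Gharan \cite{KKO} prove that $\tau\le(3/2-\eps_0)\HK$ in every metric, for an absolute constant $\eps_0>0$. Seb\H{o} and Vygen \cite{SV} prove that $\tau\le\frac75\HK$ in graphic metrics.

\begin{theorem}\label{thm:metric}
There is an algorithm running in $n^{2-\Omega(1)}$ time that w.h.p.\ $3/2$-approximates metric TSP. For every fixed $\eps>0$, there is one running in $n^{2-\Omega_\eps(1)}$ time that w.h.p.\ $(7/5+\eps)$-approximates graphic TSP.
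\end{theorem}
\begin{proof}
If $\HK\le\tau\le\beta\HK$, then Theorem~\ref{thm:main} with accuracy $\eps'$ gives $\tau\le\beta\widetilde\HK\le\beta(1+\eps')\tau$. Take $\beta=3/2-\eps_0$ and $\eps'=\eps_0/2$ for the first statement. Take $\beta=7/5$ and $\eps'=\eps/2$ for the second.
\end{proof}

A recent preprint of Gupta, Sohrabi, and Tun\c{c}el \cite{GST} bounds the graphic gap by $89/64$. The same argument then gives the factor $89/64+\eps$.

\section{Lower Bound for Approximating the Held--Karp Bound}

Azarmehr, Behnezhad, Roghani, and Rubinstein \cite{ABRR} prove the following. For every $\delta>0$ there is $\eps_1>0$ such that estimating $\mu(G)$ within $\eps_1n$, with probability $2/3$, requires $\Omega(n^{2-\delta})$ adjacency matrix queries on bipartite graphs. We combine this with a variant of the layered reduction of \cite{BRRS}.

\begin{theorem}\label{thm:lower}
For every $\delta>0$ there is $\eps>0$ such that $(1+\eps)$-approximating $\HK$ with probability $2/3$ requires $\Omega(n^{2-\delta})$ queries, even in $(1,2)$-metrics.
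\end{theorem}
\begin{proof}
Let $G=(V,E)$ be bipartite with $n$ vertices, and let $m=\lceil2/\eps_1\rceil$. Define $G'$ on $V\times[m]$ by joining $(u,i)$ to $(v,i+1)$ whenever $uv\in E$. Consider its $(1,2)$-metric. Each distance query costs at most one query to $G$.

Each edge of a matching of $G$ gives two paths with $m-1$ edges in $G'$, and all these paths are disjoint. By K\H{o}nig's theorem, $G'$ has a vertex cover of size $m\mu(G)$. The solution of Proposition~\ref{prop:degree} has weight $2mn-\HK$ on $G'$, and all its degrees are $2$. Therefore
\[
2(m-1)\mu(G)\le\rho(G')\le2mn-\HK\le2m\mu(G).
\]
A $(1+\eps)$-approximation of $\HK\le2mn$ thus determines $\mu(G)$ within $\eps n+n/m$. Take $\eps=\eps_1/2$.
\end{proof}

\end{document}
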